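\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\map}{\mathrm{map}}

\title[The exact stable range in odd dimensions]{The exact rational stable range for diffeomorphisms of some odd-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

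\begin{document}

\begin{abstract}
Ebert and Reinhold computed the rational cohomology of $B\Diff_\partial(U_{g,1}^n)$, where $U_{g,1}^n=\#^g(S^n\times S^{n+1})\setminus\mathrm{int}(D^{2n+1})$, in degrees up to $\min(\frac{g-4}{2},n-3)$. We replace the bound in $g$ by the best possible one, for all $n\geq 4$ and $g\geq 3$. The cohomology is stable exactly up to degree $2g-5$ for even $g$, up to degree $2g-3$ for $g=3,5,7,9,11,15$, and up to degree $2g-6$ for all other odd $g$. In the last case, the first unstable classes are counted by the cusp forms of weight $g-1$.

The proof combines Franke's filtration of the space of automorphic forms with embedding calculus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context: the theorem of Ebert and Reinhold}

Consider the manifolds
\[
U_{g,1}^n:=\#^g(S^n\times S^{n+1})\setminus \mathrm{int}(D^{2n+1})
\]
and the groups $\cD_g:=\Diff_\partial(U_{g,1}^n)$. Let $B\cD_\infty$ be the homotopy colimit of the spaces $B\cD_g$. The Pontrjagin--Thom construction gives maps
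\[
\beta_g^n:B\cD_g\to B\cD_\infty\to\Omega^\infty_0\mathrm{MT}\theta^n_{2n+1},
\]
where $\theta^n_{2n+1}$ is the $n$-connected cover of $BO(2n+1)$. The main theorem of Ebert and Reinhold \cite{ER} says that the following holds in degrees $*\leq\min(\frac{g-4}{2},n-3)$.
\begin{quote}
$(\ast)$ In rational cohomology, $(\beta_g^n)^*$ is onto. Its kernel is generated, as an ideal, by the classes of degree $1$ and by the classes $\mu_{L_m}$ associated with the Hirzebruch $L$-class.
\end{quote}
The two bounds answer different questions. The bound $n-3$ says how much of $H^*(B\cD_\infty;\bQ)$ is computed. The bound $\frac{g-4}{2}$, taken from Perlmutter's stability theorem \cite{Perl}, says how well $B\cD_\infty$ approximates $B\cD_g$. This paper settles the second question.

\subsection{Main result}

Let $s_k$ be the dimension of the space of cusp forms of weight $k$ for $\SL_2(\bZ)$. We call an odd $g\geq3$ \emph{exceptional} if $s_{g-1}=0$, that is, if $g\in\{3,5,7,9,11,15\}$. Put
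\[
r(g):=\begin{cases}2g-5 & g\text{ even},\\ 2g-3 & g\text{ exceptional},\\ 2g-6 & g\text{ odd and not exceptional}.\end{cases}
\]

\begin{MainThm}\label{thmA}
Let $n\geq4$ and $g\geq3$.
\begin{enumerate}
\item The map $H^k(B\cD_\infty;\bQ)\to H^k(B\cD_g;\bQ)$ is bijective for $k\leq r(g)$.
\item For $k=r(g)+1$, it is injective and not surjective. If $g$ is odd and not exceptional, its cokernel has dimension $s_{g-1}$.
\item Statement $(\ast)$ holds in degrees $*\leq\min(r(g),n-3)$, and $(\beta_g^n)^*$ is not surjective in degree $r(g)+1$.
\end{enumerate}
\end{MainThm}

\begin{rem}
\begin{enumerate}
\item In particular $\frac{g-4}{2}$ can always be replaced by $2g-6$.
\item In parts (1) and (2), the degree is not bounded in terms of $n$. The bound $n-3$ enters part (3) only through the computation of $H^*(B\cD_\infty;\bQ)$ in \cite{ER}, which we quote and do not improve.
\item We do not treat $n\leq3$ or $g\leq2$. There the theorem of \cite{ER} says nothing in positive degrees.
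\item Part (1) also holds for block diffeomorphisms and for homotopy automorphisms, by Theorems \ref{thmB} and \ref{thmC} below.
\end{enumerate}
\end{rem}

\subsection{Relation to earlier work}

For diffeomorphisms of $U^n_{g,1}$, the best range that we know of in the literature is Perlmutter's, which holds integrally. Grey \cite{Grey} proved rational stability with slope $\frac12$ for block diffeomorphisms and homotopy automorphisms. Stoll \cite{Stoll} obtained slope $1$ for homotopy automorphisms. An extension of the stable computation of \cite{ER} to about degree $2n$ is announced in \cite{BS}. For $\#^g(S^n\times S^n)$, Krannich \cite{Kra} used the cohomology of arithmetic groups to improve the ranges for block diffeomorphisms and homotopy automorphisms.

For $\GL_g(\bZ)$, Borel's stable range \cite{Borel} was improved by Li--Sun \cite{LiSun} to one of slope $1$; see also \cite{KMP}. Franke \cite{Franke2} analysed the summand of the cohomology which belongs to the constant functions, and Lemma \ref{lem:borelsummand} below concerns a small part of that summand. Automorphic forms are used to study $\SL_g(\bZ)$ beyond the stable range in \cite{GG}. Our use of embedding calculus follows Kupers \cite{Kup} and Kupers--Randal-Williams \cite{KRW}.

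\subsection{Method of proof and outline of the paper}

The action on $H_n(U_{g,1}^n;\bZ)$ gives a map $B\cD_g\to BG_g$, where $G_g:=\GL_g(\bZ)$. We show that $G_g$ is responsible for the first failure of stability. For $\lambda=(\lambda_1\geq\dots\geq\lambda_g)\in\bZ^g$, let $E_\lambda$ be the irreducible representation of $\GL_g$ with highest weight $\lambda$, and let $|\lambda|:=\sum_i|\lambda_i|$.

\begin{MainThm}\label{thmB}
Let $g\geq3$.
\begin{enumerate}
\item If $\lambda\neq0$, then $H^p(G_g;E_\lambda)=0$ for $p+|\lambda|\leq2g-4$. For odd $g$, this holds for $p+|\lambda|\leq 2g-3$.
\item The group $H^k(G_\infty,G_g;\bQ)$ is zero for $k\leq r(g)+1$ and nonzero for $k=r(g)+2$. If $g$ is odd and not exceptional, this nonzero group has dimension $s_{g-1}$.
\end{enumerate}
\end{MainThm}

We prove this in \S\ref{sec:arith}, by estimating the degrees of all terms in Franke's spectral sequence. It matters that the group is $\GL_g(\bZ)$ and not $\SL_g(\bZ)$. For the latter, there are terms of degree about $g$, on which matrices of determinant $-1$ act by a sign.

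Let $\tilde\cD_g$ be the block diffeomorphism group of $U_{g,1}^n$ and $\cH_g$ its monoid of homotopy automorphisms, both relative to the boundary. Put
\[
D:=2g-2\ \text{ if $g$ is exceptional},\qquad D:=2g-4\ \text{ otherwise}.
\]

\begin{MainThm}\label{thmC}
Let $n\geq4$ and $g\geq3$, and let $X_g$ be one of $B\cD_g$, $B\tilde\cD_g$, $B\cH_g$. Then
\[
H^k(G_\infty,G_g;\bQ)\to H^k(X_\infty,X_g;\bQ)
\]
is bijective for $k\leq D$ and injective for $k=D+1$.
\end{MainThm}

The main point is that $\pi_q(X_g)\otimes\bQ$ is built from representations $E_\lambda$ with $|\lambda|\leq q$, compatibly with stabilization. We make this precise in \S\ref{sec:rep} and prove it in \S\ref{sec:homotopy}. Theorems \ref{thmC} and \ref{thmA} are deduced in \S\ref{sec:end}.

\subsubsection*{Notations}
We abbreviate $U_g:=U_{g,1}^n$ and $N_g:=H_n(U_g;\bQ)=\bQ^g$, so that $H_{n+1}(U_g;\bQ)$ is the dual $N_g^\vee$. The ground field is $\bC$ in \S\ref{sec:arith} and $\bQ$ afterwards.

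\section{The cohomology of the general linear group}\label{sec:arith}

\subsection{Franke's filtration}

Let $\SL_m^\pm(\bR)$ be the group of matrices of determinant $\pm1$, and let $\cA^2_m$ be the space of square-integrable automorphic forms on $G_m\backslash\SL_m^\pm(\bR)$. For an $(\mathfrak{sl}_m,O(m))$-module $\mathcal M$ and a dominant weight $\mu\in\bZ^m$, write
\[
H^*(\mathcal M;\mu):=H^*(\mathfrak{sl}_m,O(m);\mathcal M\otimes E_\mu).
\]

Fix a dominant $\lambda\in\bZ^g$. Put $\rho_j:=\frac{g+1}{2}-j$ and $x_j:=\lambda_j+\rho_j$, so that $x_1>\dots>x_g$. Let $\pi$ be a partition of the set $\{x_1,\dots,x_g\}$. Number its blocks $Y_1,\dots,Y_s$ so that their arithmetic means weakly increase, breaking ties arbitrarily. Put $g_i:=|Y_i|$ and
\[
\ell(\pi):=\#\{(x,y)\in Y_i\times Y_j\mid i<j,\ x<y\}.
\]
List the blocks in this order, each of them in decreasing order, and subtract $\rho$. The result is a concatenation of dominant weights $\mu^i\in\bZ^{g_i}$. If $x_j$ has moved to position $j'$, the entry in that position is
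\begin{equation}\label{eq:shift}
\lambda_j+j'-j.
\end{equation}
Let $T(\pi)$ be the graded vector space $\bigotimes_iH^*(\cA^2_{g_i};\mu^i)$, with degrees raised by $\ell(\pi)$.

\begin{thm}[Franke]\label{thm:franke}
Let $\cA$ be the space of automorphic forms on $G_g\backslash\SL_g^\pm(\bR)$ whose generalized infinitesimal character is that of $E_\lambda^\vee$.
\begin{enumerate}
\item $H^*(G_g;E_\lambda)\cong H^*(\cA;\lambda)$.
\item The module $\cA$ has a finite filtration whose associated graded is a direct sum, over all partitions $\pi$, of modules with cohomology $T(\pi)$. The partitions whose blocks all have the same mean make up the smallest submodule in the filtration.
\item The forms with cuspidal support on the Borel subgroup are a direct summand $\cA_B$ of the filtered module $\cA$. Its terms are obtained by replacing each $\cA^2_{g_i}$ by the constant functions $\bC$.
\item Let $\lambda=(t,\dots,t)$, and let $\pi$ be a partition into at least two intervals. The component belonging to $\pi$ of the constant term along the standard parabolic of type $(g_1,\dots,g_s)$ induces a map
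\[
c_\pi:H^p(\cA_B/\bC;\lambda)\to H^{p-\ell(\pi)}\Bigl(\prod_iG_{g_i};\bigotimes_iE_{\mu^i}\Bigr).
\]
These maps are transitive under refinement of partitions. On the filtration step in which $\pi$ occurs, $c_\pi$ is the projection to the summand of $\pi$, followed by the map induced by the inclusion of the constant functions.
\end{enumerate}
\end{thm}

\begin{proof}[References]
Take $\GL_g(\hat\bZ)$-invariants in \cite{Franke}. Part (1) is Theorem 18 there. The filtration is constructed in \S6, separately for each associate class of parabolic subgroups, which gives (3). It is defined by the exponents of constant terms, with exponent zero at the bottom. Theorem 14 describes the quotients. They are induced from square-integrable forms on Levi subgroups, multiplied by polynomials and by an exponent in the closed positive chamber. They are detected by the corresponding constant terms, which gives (4). Their cohomology is computed by Kostant's theorem; see Theorem 19.

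For $\GL_g$, a Kostant representative $w$ is an ordered partition of $\{x_1,\dots,x_g\}$. Its length is $\ell(\pi)$, and $w(\lambda+\rho)-\rho=(\mu^1,\dots,\mu^s)$. The exponent is the restriction of $-w(\lambda+\rho)$ to the centre of the Levi subgroup. It lies in the closed positive chamber exactly if the means weakly increase. The colimit in Theorem 14 identifies the different ways of breaking ties. It involves no automorphisms, because the $x_j$ are distinct.
\end{proof}

\subsection{The discrete spectrum}

A \emph{string} of length $k$ is a set of the form $\{y,y+1,\dots,y+k-1\}$. We shall cut sets into \emph{atoms} of two kinds. A \emph{single} of length $k$ is one such string, and a \emph{double} of length $k$ is a union of two disjoint ones.

\begin{thm}\label{thm:discrete}
The module $\cA_m^2$ is a direct sum of modules $\sigma[k]$. There is one for each factorization $m=ak$ and each cuspidal automorphic representation $\sigma$ of $\mathrm{PGL}_a$ over $\bQ$ of level one. Suppose that $H^*(\sigma[k];\mu)\neq0$.
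\begin{enumerate}
\item The entries of $\mu+\rho$ form $a$ disjoint strings of length $k$, placed symmetrically about their mean. Pairing opposite strings gives $\lfloor a/2\rfloor$ doubles, and a central single if $a$ is odd.
\item The cohomology vanishes in degrees below
\[
\lfloor a/2\rfloor\frac{k(k+1)}{2}+\frac12\sum_{\{A,A'\}}|A||A'|,
\]
where the sum is over unordered pairs of distinct atoms.
\item If $a=1$, then $\sigma[k]=\bC$ and $\mu=(t,\dots,t)$. For even $t$, $H^*(\bC;\mu)$ is an exterior algebra with one generator in each of the degrees $5,9,13,\dots$ up to $2m-1$. For odd $t$, it is zero if $m$ is odd, and it begins with the Euler class in degree $m$ if $m$ is even.
\item If $a\geq2$, let $w$ be the distance between the centres of the outermost strings. Then $w\geq11$. If $w\leq14$, then $a=2$ and $w=11$.
\item If $a=2$, then $\sigma$ belongs to a normalized cuspidal eigenform of weight $w+1$ for $\SL_2(\bZ)$. Conversely, for such an eigenform, $H^3(\sigma[2];\mu)$ is one-dimensional whenever $\mu+\rho$ consists of two strings of length $2$ at distance $w$.
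\end{enumerate}
\end{thm}

\begin{proof}[References]
The decomposition is due to M\oe glin--Waldspurger \cite{MW}. The centres of the strings, minus their mean, form the infinitesimal character of $\sigma$. So $\sigma$ is regular algebraic up to a twist, and $\sigma_\infty$ is tempered \cite[Lemme 4.9]{Clozel}. Hence $\sigma[k]$ is induced from $\lfloor a/2\rfloor$ Speh representations of $\GL_{2k}(\bR)$ and, for odd $a$, a character of $\GL_k(\bR)$. This is a cohomological representation attached to
\[
L=\GL_k(\bC)^{\lfloor a/2\rfloor}\times\GL_k(\bR)^{a-2\lfloor a/2\rfloor}.
\]
Its cohomology is computed in \cite{Speh,VZ}. It vanishes below half the codimension of the symmetric space of $L$ in that of $\GL_m(\bR)$, which is the number in (2). The same computation gives (5). Part (3) is the cohomology of $SU(m)/SO(m)$ with its action of $O(m)/SO(m)$. Part (4) is contained in the classification of Chenevier--Lannes \cite[Theorem F]{CL}, where $w$ is the motivic weight.
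\end{proof}

\subsection{A degree estimate}

A \emph{contribution} is a partition $\pi$ together with a summand $\sigma_i[k_i]$ of each $\cA^2_{g_i}$, such that the resulting summand of $T(\pi)$ is nonzero. It cuts $\{x_1,\dots,x_g\}$ into atoms. Each atom is symmetric about the mean of its block, and $\lambda$ is constant along each string. Let $c$ be the sum of the lengths of the doubles. Let $m_1,m_2,\dots$ be the lengths of the singles, so that $\sum m_i=g-2c$, and put $e:=\sum_{i<j}m_im_j$.

\begin{lem}\label{lem:estimate}
If a contribution is nonzero in degree $p$, then
\begin{equation}\label{eq:estimate}
p\geq\frac{c(c+1)}{2}+c(g-2c)+e.
\end{equation}
The right hand side can be increased
\begin{enumerate}
\item[(a)] by $1$ if there is more than one double;
\item[(b)] by $km$ if a double of length $k$ lies entirely on one side of a single of length $m$;
\item[(c)] by $m$ if a single of length $m$ is a block whose weight $\mu^i$ has odd entries. In this case $m$ is even.
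\end{enumerate}
If $c>0$, then moreover $|\lambda|\geq12-g$.
\end{lem}

\begin{proof}
Let $A\subset Y_i$ and $A'\subset Y_j$ be atoms with $i<j$, and let $y\leq y'$ be their means. The involution $(x,x')\mapsto(2y-x,2y'-x')$ of $A\times A'$ sends each pair with $x>x'$ to a pair with $x<x'$. So $A\times A'$ adds at least $\frac12|A||A'|$ to $\ell(\pi)$; this familiar estimate occurs for instance in \cite{LiSch}. If one atom lies entirely on one side of the other, then $A$ is the lower one, and $A\times A'$ adds $|A||A'|$. This always happens for two singles, which necessarily belong to different blocks.

Adding the bounds of Theorem \ref{thm:discrete}(2), and writing $l_1,l_2,\dots$ for the lengths of the doubles, we get
\[
p\geq\sum_i\frac{l_i(l_i+1)}2+2\sum_{i<j}l_il_j+c(g-2c)+e.
\]
The first two terms add up to $\frac{c(c+1)}2+\sum_{i<j}l_il_j$. This proves \eqref{eq:estimate}, (a) and (b). Item (c) is Theorem \ref{thm:discrete}(3). If $c>0$, Theorem \ref{thm:discrete}(4) gives $11\leq x_1-x_g\leq g-1+|\lambda|$.
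\end{proof}

\begin{lem}\label{lem:classification}
Let $g\geq3$ and let $|\lambda|$ be even. Consider a contribution which is nonzero in a degree $p$ with
\[
p\leq2g-5\quad\text{and}\quad p+|\lambda|\leq2g-3.
\]
Then one of the following holds.
\begin{enumerate}
\item $\lambda=0$, and the contribution is that of the constant functions $\bC\subset\cA^2_g$.
\item $\lambda=0$ and $p=2g-5$. The blocks are the single $\{x_3,\dots,x_{g-2}\}$ and the double $\{x_1,x_2,x_{g-1},x_g\}$, and the latter carries $\sigma[2]$ for an eigenform of weight $g-1$.
\item $g$ is even and $p+|\lambda|=2g-3$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The case $c=0$.} Suppose that there is only one block, so that $\lambda=(t,\dots,t)$. If $t\neq0$ is even, then $|\lambda|\geq2g$. If $t$ is odd, then $p\geq g$ and $|\lambda|\geq g$. Hence $t=0$, which is (1).

If there are several blocks, then $e\leq2g-5$ forces two blocks, of sizes $1$ and $g-1$. Thus $p\geq g-1$. Let $t$ be the value of $\lambda$ on the long block. By \eqref{eq:shift}, the weight of this block has entries $t\pm1$. If $t=0$, then $p\geq2g-2$ by (c), and otherwise $|\lambda|\geq g-1$. Both contradict the hypothesis.

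\emph{The case $c=1$.} Here $g-1+e\leq2g-5$. So $g\geq4$, and there is only one single, since two or more would give $e\geq g-3$. Its length $g-2$ differs from that of the double, so it is a block. By (b), the double is $\{x_1,x_g\}$. If $t$ is the value of $\lambda$ on the single, its weight again has entries $t\pm1$. If $t=0$, then $p\geq2g-3$ by (c). Otherwise $|\lambda|\geq g-1$, because $\lambda$ is dominant, and so $p+|\lambda|\geq2g-2$. Both are impossible.

\emph{The case $c=2$.} Now \eqref{eq:estimate} reads $p\geq2g-5+e$. Hence $p=2g-5$ and $|\lambda|\leq2$, so that $g\geq10$. By (a) and (b), the atoms are the two listed in (2). Their lengths differ, so they are the blocks. As $\lambda$ is constant along strings, it is $0$, $(1,1,0,\dots,0)$ or $(0,\dots,0,-1,-1)$. The eigenform has weight $g-1+\frac12|\lambda|$, which must be even. We get (2) if $\lambda=0$, and (3) otherwise.

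\emph{The case $c\geq3$.} Adding $|\lambda|\geq12-g$ to \eqref{eq:estimate} gives
\[
p+|\lambda|-(2g-3)\geq(c-3)(g-2c)+\frac{(c-5)(c-6)}{2}.
\]
Both summands are nonnegative, so both vanish. Thus $g=2c$, and (3) holds.
\end{proof}

\subsection{The first unstable classes}

\begin{lem}\label{lem:borelsummand}
Let $g\geq3$ and $\lambda=0$. If $g$ is even, then $H^{2g-4}(\cA_B/\bC;0)\neq0$. If $g$ is odd, then $H^p(\cA_B/\bC;0)=0$ for $p\leq2g-3$.
\end{lem}

\begin{proof}
The contributions to $\cA_B/\bC$ are partitions into at least two intervals. We denote them by their sequences of lengths, read from $x_1$ to $x_g$. Ordering by means reverses the intervals. So $\ell(\pi)=e$, and by \eqref{eq:shift} the weight of an interval of length $m$ has entries congruent to $g-m$ modulo $2$.

Let $g$ be even. By Theorem \ref{thm:discrete}(3), only partitions into even intervals contribute, and for these $e$ is even and at least $2g-4$. The partition $(2,g-2)$ contributes in degree $2g-4$. Nothing contributes in degree $2g-5$ or $2g-3$. This proves the first claim.

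Let $g$ be odd and put $m:=g-2$. Each even interval now adds its length to the degree. Two intervals, of even length $a$ and odd length $g-a$, thus contribute only in degrees $\geq a(g-a+1)\geq2g-2$. For three or more intervals we have $e\geq2g-3$, with equality only for
\[
\pi_1=(1,1,m),\qquad\pi_2=(1,m,1),\qquad\pi_3=(m,1,1).
\]
So only $p=2g-3$ remains. In this degree each $\pi_i$ contributes a copy of $H^0$ of its Levi subgroup, which $c_{\pi_i}$ detects. A nonzero class has nonzero image in the graded quotient of the smallest filtration step from which it comes. By Theorem \ref{thm:franke}(4), a class $z\in H^{2g-3}(\cA_B/\bC;0)$ is therefore zero if all $c_{\pi_i}(z)$ are.

The map $c_{\pi_1}$ factors through $c_{(2,m)}$. The target of the latter is zero, since $H^*(G_2;\det)=0$. Hence $c_{\pi_1}(z)=0$, and likewise $c_{\pi_3}(z)=0$. This finishes the case $g=3$. For $g\geq5$, consider
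\[
z':=c_{(1,m+1)}(z)\in H^m(G_{m+1};\det).
\]
It lies in the summand $W$ of this group which is given by Theorem \ref{thm:franke}(3). We have $c_{(1,m)}(z')=c_{\pi_1}(z)=0$ and $c_{(m,1)}(z')=c_{\pi_2}(z)$.

We claim that $\dim W\leq1$. For $G_{m+1}$ with coefficients in $\det$, the only terms of the Borel summand in degree $m$ are the two lines given by $(1,m)$ and $(m,1)$. In degree $m+1$, the constant functions contribute the Euler class, which vanishes in the cohomology of $\SL_{m+1}(\bZ)$ by Sullivan's theorem \cite{Sul}. So it is hit by a differential, and the claim follows.

The automorphism $\gamma\mapsto(\gamma^\top)^{-1}$ preserves $W$ and exchanges the kernels of $c_{(1,m)}$ and $c_{(m,1)}$. Since $\dim W\leq1$, the two kernels in $W$ agree. Therefore $c_{\pi_2}(z)=0$, and $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) If $|\lambda|$ is odd, the central element $-1\in G_g$ acts by $-1$ on $E_\lambda$, and all cohomology vanishes. Otherwise $|\lambda|\geq2$, and Lemma \ref{lem:classification} shows that there is no contribution in the stated range.

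(2) By \cite{Borel}, $H^*(G_\infty)$ is an exterior algebra on classes of degrees $5,9,\dots$. Restriction to $G_g$ factors through a map to $H^*(\bC;0)$, which is bijective in degrees $\leq2g$. Comparing long exact sequences gives
\[
\dim H^{p+1}(G_\infty,G_g)=\dim H^p(\cA/\bC;0)\qquad(p\leq2g-1).
\]
By Lemma \ref{lem:classification}, this vanishes for $p\leq2g-6$. In degree $2g-5$, only the contributions in item (2) of that lemma occur. There the single has weight entries $\pm2$, the double contributes in degree $3$, and $\ell(\pi)=2(g-4)$. So these terms have total dimension $s_{g-1}$. Both blocks have mean zero. The terms therefore lie in the smallest filtration step and support no differential. No differential hits them, for degree reasons. Thus
\[
\dim H^{2g-4}(G_\infty,G_g)=s_{g-1}.
\]
This settles the odd, non-exceptional case. For even $g$ we have $s_{g-1}=0$, and Lemma \ref{lem:borelsummand} gives $H^{2g-3}(G_\infty,G_g)\neq0$.

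Let $g$ be exceptional. We claim that no contribution with $c>0$ occurs in degrees $\leq2g-3$. For $g\leq11$, this is the last sentence of Lemma \ref{lem:estimate}. For $g=15$, Theorem \ref{thm:discrete}(4) shows that every double is a union of sets $\{x_i,x_{i+11}\}$, so $c\leq4$. If $c=1$, then $10$ entries lie between the two entries of the double and $3$ lie outside, so $e\geq30$. If $c=2$, the doubles cannot fill out $\{x_1,x_2,x_{14},x_{15}\}$, so there are at least two singles and $p\geq25+10$. If $c=3$ or $4$, then \eqref{eq:estimate} gives $p\geq33$. In all cases $p>27$, as claimed.

Together with Lemma \ref{lem:borelsummand}, this gives $H^k(G_\infty,G_g)=0$ for $k\leq2g-2$. Finally, for odd $g$ the Borel class of degree $2g-1$ vanishes on $G_g$, by Bismut--Lott \cite{BL}; see also \cite{Franke2}. Hence $H^{2g-1}(G_\infty,G_g)\neq0$.
\end{proof}

\section{Representations and stabilization}\label{sec:rep}

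\subsection{Tame pairs}

From now on, fix $g\geq3$ and $h>2g+2$. Let $\Gamma_g\to\Gamma_h$ be a homomorphism between groups with compatible surjections to $G_g$ and $G_h$. A \emph{pair} $M$ consists of finite-dimensional representations $M_g$ of $\Gamma_g$ and $M_h$ of $\Gamma_h$, and a $\Gamma_g$-equivariant map $M_g\to M_h$. Pairs form an abelian category with a tensor product. Everything in this subsection applies to $\GL_g(\bQ)\to\GL_h(\bQ)$ as well.

The coordinate inclusions define pairs $N$ and $N^\vee$. We say that $T^{a,b}:=N^{\otimes a}\otimes(N^\vee)^{\otimes b}$ has \emph{size} $a+b$. Contractions are morphisms of pairs. For partitions $\alpha$ of $a$ and $\beta$ of $b$, let $V_{\alpha,\beta}$ be the subpair of traceless tensors in $S_\alpha(N)\otimes S_\beta(N^\vee)$. Each of its two components is irreducible with highest weight $(\alpha_1,\alpha_2,\dots,-\beta_2,-\beta_1)$, or zero if $\alpha$ and $\beta$ together have too many rows \cite{Koike}.

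\begin{defn}
The pairs $V_{\alpha,\beta}$ with $a+b\leq g+1$ are called \emph{basic}, of size $a+b$. A pair is \emph{tame} (of size $\leq s$) if it has a finite filtration whose quotients are basic (of size $\leq s$). It is \emph{weakly tame} if it has a finite filtration whose quotients are quotients of basic pairs.
\end{defn}

The first part of the next lemma is an instance of Ringel's process of simplification \cite{Ringel}. The last is a finite version of the socle filtration for $\GL_\infty$; compare \cite{SS}.

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item The kernel, image and cokernel of a morphism of tame pairs are tame. Their basic constituents occur in the source (kernel and image) or in the target (image and cokernel).
\item A morphism from a weakly tame pair to a tame pair has tame image and weakly tame kernel.
\item If $a+b\leq g+1$, each direct summand of $T^{a,b}$ is tame of size $\leq a+b$. The quotient of $S_\alpha(N)\otimes S_\beta(N^\vee)$ by $V_{\alpha,\beta}$ is tame of smaller size.
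\end{enumerate}
\end{lem}

\begin{proof}
(1) The $h$-components of the basic pairs are absolutely irreducible and mutually non-isomorphic, because $\SL_h(\bZ)$ is Zariski dense in $\SL_h$ and $h>2g+2$. Their structure maps are injective. So a morphism between basic pairs is zero or an isomorphism.

A nonzero morphism from a basic pair $V$ to a tame pair $M$ is injective with tame cokernel. Indeed, if $M^i$ is the first filtration step containing the image, then $V\to M^i/M^{i-1}$ is an isomorphism, and so $M^i=V\oplus M^{i-1}$. For a general $f:M'\to M$, let $V\subset M'$ be the first filtration step. Pass to $M'/V\to M/f(V)$, and use induction on the length of $M'$.

(2) Let $M^i$ be the filtration of the source, and let $I^i$ be its image in the target $M$. Assume inductively that $I^{i-1}$ is tame, and choose a surjection $V\to M^i/M^{i-1}$ from a basic pair. Then $V\to M/I^{i-1}$ is zero or injective. So $I^i$ is tame, and the kernel of $M^i/M^{i-1}\to M/I^{i-1}$ is a quotient of $V$ or zero. These kernels are the quotients of a filtration of the kernel of the morphism.

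(3) Let $K_j\subset T^{a,b}$ be the common kernel of all $(j+1)$-fold contractions. The $j$-fold contractions embed $K_j/K_{j-1}$ into a sum of copies of the traceless part of $T^{a-j,b-j}$, which is a sum of basic pairs. We claim that this embedding is onto. We may assume $j\geq1$, and it suffices to hit each highest weight vector $v$ in each copy. Such a vector involves at most $a+b-2j$ coordinates, so at least $2j-1\geq j$ coordinates are unused. Insert $j$ distinct unused basis vectors and their duals in the positions of the given contraction. The resulting tensor is sent to $v$ by this contraction, and to zero by all other $j$-fold contractions. This proves the claim, and (1) handles direct summands.
\end{proof}

\subsection{A vanishing result}

For a map $X_g\to X_h$ which induces $\Gamma_g\to\Gamma_h$ on fundamental groups, let $H_*(X_h,X_g;M)$ be the homology of the mapping cone of $C_*(X_g;M_g)\to C_*(X_h;M_h)$. We say that $M$ has \emph{weight} $\leq w$ if it has a finite filtration whose quotients are summands of tensor products of basic pairs of total size $\leq w$. Weights add under tensor products. The $i$th symmetric and exterior powers of a pair of weight $\leq w$ have weight $\leq iw$.

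\begin{prop}\label{prop:base}
If $M$ has weight $\leq w$, where $w\geq1$, then $H_p(BG_h,BG_g;M)=0$ for $p+w\leq D$.
\end{prop}

\begin{proof}
We may assume that $M=\bigotimes_iV_{\alpha_i,\beta_i}$. Let $M''$ be its quotient pair of coinvariants under $\GL_g(\bQ)$ and $\GL_h(\bQ)$. We claim that $M''_g\to M''_h$ is an isomorphism.

The corresponding statement holds for $T^{a,b}$ with $a+b\leq2g$, by the fundamental theorems of invariant theory. There are no invariant linear forms if $a\neq b$, and the complete contractions are a basis for them if $a=b\leq g$. Hence it holds for the summand $\bigotimes_iS_{\alpha_i}(N)\otimes S_{\beta_i}(N^\vee)$. By Lemma \ref{lem:tame}(3), this summand is filtered by $M$ and by tensor products of basic pairs of smaller total size. Coinvariants are exact on algebraic representations, so the claim follows by induction on the total size.

Since $p\leq D-1\leq r(g)+1$, Theorem \ref{thmB}(2) for $g$ and for $h$ now gives $H_p(BG_h,BG_g;M'')=0$. The components of $M':=\ker(M\to M'')$ are sums of representations $E_\lambda$ with $0<|\lambda|\leq w$. By Theorem \ref{thmB}(1) and duality, $H_p(G_h;M'_h)$ and $H_{p-1}(G_g;M'_g)$ vanish. So $H_p(BG_h,BG_g;M')=0$ as well.
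\end{proof}

\section{Homotopy calculations for the automorphism spaces}\label{sec:homotopy}

Let $n\geq4$, let $X$ stand for one of $B\cD$, $B\tilde\cD$, $B\cH$, and put $\Gamma:=\pi_1(X)$. When the index is omitted, we mean the objects for $g$ and $h$ together with the stabilization map. For example, $\tilde H_*(U)$ and $\tilde H^*(U)$ both consist of the pairs $N$ and $N^\vee$; in cohomology the structure map is extension by zero. From here on, all homotopy groups except $\Gamma$ are rationalized. The goal of this section is the following.

\begin{prop}\label{prop:homotopy}
\begin{enumerate}
\item The map $\Gamma\to G$ is onto. Its kernel contains with finite index a normal subgroup $J$ of $\Gamma$ such that $H_q(J)=\Lambda^q(A)$ as pairs, where $A$ is $0$, $N$ or $N^\vee$.
\item For $2\leq q<2g-2$, the pair $\pi_q(X)$ is tame of size $\leq q$. The pair $\pi_{2g-2}(X)$ is weakly tame.
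\end{enumerate}
\end{prop}

We repeatedly use that the rational homotopy groups of a simply connected wedge of spheres form a free Lie algebra. The filtration by bracket length is natural, and its associated graded is the free Lie algebra on the desuspended reduced homology. In particular, $\pi_r(U)$ is filtered by summands of sums of pairs $T^{a,b}$ with
\begin{equation}\label{eq:words}
(a+b)(n-1)+1\leq r.
\end{equation}

\subsection{Homotopy automorphisms and block diffeomorphisms}

\begin{proof}[Proof of Proposition \ref{prop:homotopy} for $B\cH$ and $B\tilde\cD$]
The map $\pi_0(\cH_g)\to G_g$ has finite kernel, and every element of $G_g$ is realized by a diffeomorphism; see \cite[\S3.2 and \S4.2]{ER}. So (1) holds for $B\cH$, with $J=1$.

Consider the fibre sequence given by restricting pointed self-equivalences of $U$ to the boundary. The boundary inclusion is a sum $\sum_j[u_j,v_j]$ of Whitehead products of the generators of $\pi_*(U)$. For $q\geq2$, restriction induces a morphism of pairs
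\begin{equation}\label{eq:restriction}
\pi_{q-1}(\map_*(U,U),\mathrm{id})\to\pi_{2n+q-1}(U),
\end{equation}
which evaluates a derivation on $\sum_j[u_j,v_j]$; see \cite[\S3]{BM}. It is onto, since every element of the target is a sum of brackets with generators. Hence $\pi_q(B\cH)$ is its kernel.

The source of \eqref{eq:restriction} is an extension of $H^n(U)\otimes\pi_{n+q-1}(U)$ by $H^{n+1}(U)\otimes\pi_{n+q}(U)$. By \eqref{eq:words}, all sizes in the source and the target are at most $\lfloor2+\frac q{n-1}\rfloor$. For $2\leq q\leq2g-2$, this is at most $\min(q,g+1)$. By Lemma \ref{lem:tame}, $\pi_q(B\cH)$ is tame of size $\leq q$.

For block diffeomorphisms, let $J$ be the kernel of $\pi_0(\tilde\cD)\to\pi_0(\cH)$. We use \cite[Theorem 1.1]{BM}, in the form given in \cite[\S3.2]{ER}. It says that the covering of $B\tilde\cD$ with fundamental group $J$ is nilpotent, and that the derivative is a rational equivalence from it to the homotopy quotient of $\map_*(U,BO)^0$ by the identity component of $\cH$. Here $\map_*(U,BO)^0$ is the component of the constant map, which is a fixed point. We obtain exact sequences of pairs
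\[
0\to\bigoplus_m\tilde H^{4m-q}(U)\to\pi_q(B\tilde\cD)\to\pi_q(B\cH)\to0\qquad(q\geq2),
\]
which proves (2). Moreover $J$ is nilpotent, with rationalization $A=\bigoplus_m\tilde H^{4m-1}(U)$. This proves (1).
\end{proof}

For $n\geq4$, the map $B\cD\to B\tilde\cD$ is an isomorphism on fundamental groups, and its fibre has no rational homotopy in degrees $\leq3$. This follows from the theorems of Cerf, Morlet and Farrell--Hsiang as collected in \cite[\S7.1]{ER}. For $B\cD$, it therefore only remains to prove (2) for $q\geq4$.

\subsection{Using embedding calculus}

Call a graded pair $M_*$ \emph{controlled from $q_0$ on} if $M_q$ is tame of size $\leq\frac{q+5}2$ for $q_0\leq q<2g-2$, and $M_{2g-2}$ is weakly tame. We have
\[
\lfloor\tfrac{q+5}2\rfloor\leq q\ \text{ for }q\geq4,\qquad\lfloor\tfrac{q+5}2\rfloor\leq g+1\ \text{ for }q\leq2g-2.
\]
By the first inequality, it suffices to show that $\pi_*(B\cD)$ is controlled from $4$ on. By the second, a graded pair is controlled if its part of degree $q$ is filtered by summands of sums of pairs $T^{a,b}$ with $a+b\leq\frac{q+5}2$.

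\begin{lem}\label{lem:les}
Let $\dots\to C_{q+1}\to A_q\to B_q\to C_q\to A_{q-1}\to\cdots$ be an exact sequence of pairs. If $C_*$ is controlled from $q_0$ on and $A_*$ is controlled from $q_0-1$ on, then $B_*$ is controlled from $q_0$ on.
\end{lem}

\begin{proof}
The pair $B_q$ is an extension of $\ker(C_q\to A_{q-1})$ by $\mathrm{coker}(C_{q+1}\to A_q)$. Apply Lemma \ref{lem:tame}(1) and (2), and note that quotients of weakly tame pairs are weakly tame.
\end{proof}

For the spaces of embeddings and sections below, we place $\pi_{q-1}$ in degree $q$. Consider a space of sections of a fibration with simple fibre $F$ over a finite complex $K$, prescribed on a subcomplex $K'$. The fibrewise Postnikov tower and Lemma \ref{lem:les} give the following criterion.
\begin{quote}
$(\dagger)$ Suppose that for each $r$, the pairs $H^p(K,K';\pi_r(F))$, placed in degree $q=r-p+1$, are controlled from $2$ on. Then the homotopy groups of the section space are controlled from $3$ on.
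\end{quote}

\begin{proof}[Proof of Proposition \ref{prop:homotopy} for $B\cD$]
Let $\partial_0\subset\partial U_g$ be a $2n$-disc, and let $\mathcal E_g$ be the space of self-embeddings of $U_g$ which fix $\partial_0$, based at the identity. There is the Weiss fibre sequence
\[
\Diff_\partial(D^{2n+1})\to\cD_g\to\mathcal E_g;
\]
see \cite[\S4]{Kup}. Its fibre consists of the diffeomorphisms supported in a collar of $\partial U_g\setminus\partial_0$. So $\Gamma_g$ acts trivially on the homotopy groups of the fibre, and stabilization induces an isomorphism on them. They are finite-dimensional by \cite{Kup}, hence tame of size $0$. By Lemma \ref{lem:les}, it suffices to show that $\mathcal E$ is controlled from $4$ on.

Relative to $\partial_0$, the manifold $U_g$ has handle dimension $n+1\leq(2n+1)-3$. Hence the Taylor tower $T_k\mathcal E_g$ converges: the connectivity of $\mathcal E_g\to T_k\mathcal E_g$ tends to infinity with $k$ \cite{GW,GK}. Its layers are as follows \cite{Weiss}; see also \cite{KRW}.
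\begin{itemize}
\item The first stage fibres over $\map_{\partial_0}(U_g,U_g)$. The fibre is the space of automorphisms of $TU_g$ which are the identity over $\partial_0$.
\item For $k\geq2$, the fibre $L_k$ of $T_k\to T_{k-1}$ is a space of sections over the unordered configuration space of $k$ points in $U_g$. The sections are prescribed near the diagonals and where a point is near $\partial_0$. The fibre $F_k$ is the total homotopy fibre of the cube $I\mapsto\mathrm{Emb}(I,U_g)$, $I\subset\{1,\dots,k\}$.
\end{itemize}
All this is equivariant for conjugation by $\cD_g$. It is also compatible with stabilization. Indeed, relative to the fixed disc, the source $U_h$ can be replaced up to isotopy equivalence by $U_g\sqcup U_{h-g}$. Extension by the identity is then a natural transformation of good cofunctors on this disjoint union. On the layers, it extends a section by the base section. So all exact sequences below are sequences of pairs.

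For the two section spaces in the first stage, the sizes which occur in $(\dagger)$ are at most $2+\frac q{n-1}$ and $1$, respectively. Hence $T_1\mathcal E$ is controlled from $4$ on. By Lemma \ref{lem:les}, it remains to verify the hypothesis of $(\dagger)$ for $L_k$, $k\geq2$.

Let $\Delta_k\subset U^k$ consist of the tuples with two equal entries or with an entry in $\partial_0$. Ordered configuration spaces of $U$ are simply connected. So the pair to be considered is the summand of $\Sigma_k$-invariants in
\begin{equation}\label{eq:layer}
H^p(U^k,\Delta_k)\otimes\pi_r(F_k).
\end{equation}

Filter $(U/\partial_0)^{\wedge k}$ by the number of distinct entries. The top quotient is $U^k/\Delta_k$, and the others are wedges of copies of $U^j/\Delta_j$ with $j<k$. By induction on $k$, $H^*(U^k,\Delta_k)$ is obtained, through finitely many long exact sequences as in Lemma \ref{lem:les}, from the pairs $\tilde H^*(U)^{\otimes j}$, $1\leq j\leq k$, with degrees raised by at most $k-j$. Such a piece has size $j$ and lies in degrees
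\[
p\leq j(n+1)+k-j=jn+k.
\]

The space $F_k$ is also the total homotopy fibre of the cube $I\mapsto U\setminus I\simeq U\vee\bigvee_IS^{2n}$, $I\subset\{1,\dots,k-1\}$. This cube splits. Hence $\pi_*(F_k)$ is spanned by those Lie words in $\tilde H_*(U)$ and the $k-1$ classes of the spheres $S^{2n}$ in which each of these $k-1$ classes occurs. The group $\Gamma$ fixes the homology classes of these spheres. After filtering by bracket length, the words with $i$ letters from $\tilde H_*(U)$ give pieces of size $i$, in degrees
\[
r\geq1+(k-1)(2n-1)+i(n-1).
\]

The corresponding piece of \eqref{eq:layer} has size $s=i+j$ and degree
\[
q=r-p+1\geq k(2n-2)-2n+3+i(n-1)-jn.
\]
If $s=1$, this is positive. If $s\geq2$, then $k\geq j$ and $n\geq4$ give
\[
q\geq(s-2)(n-2)-1\geq2s-5.
\]
In both cases $s\leq\frac{q+5}2$. By Lemma \ref{lem:les}, the pairs \eqref{eq:layer} are controlled in all degrees, and so are their direct summands.
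\end{proof}

\section{The endgame: from the general linear group to diffeomorphisms}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thmC}]
Factor $X\to BG$ through the Postnikov tower of $X$ as
\[
X\to\dots\to P_3X\to P_2X\to B\Gamma\to B(\Gamma/J)\to BG.
\]
Let $F\to Y'\to Y$ be one of the steps. The homology of $F$ is trivial, or is $\Lambda^*(A)$, or is the free graded-commutative algebra on $\pi_j(X)$ placed in degree $j$. By Proposition \ref{prop:homotopy}, the pair $H_q(F)$ has weight $\leq q$ for all $q\leq D$, with one possible exception: if $q=j=D=2g-2$, it is only weakly tame.

We claim that each stage $Y$ satisfies
\begin{equation}\label{eq:induction}
H_p(Y_h,Y_g;M)=0\quad\text{if $M$ has weight $\leq w$, $w\geq1$ and $p+w\leq D$}.
\end{equation}
For $Y=BG$, this is Proposition \ref{prop:base}. Assume it for $Y$. To prove it for $Y'$, we may filter $M$ and suppose that it is pulled back from $BG$. Consider the Leray--Serre spectral sequence of the map of fibrations,
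\[
E^2_{p,q}=H_p(Y_h,Y_g;H_q(F)\otimes M)\Longrightarrow H_{p+q}(Y'_h,Y'_g;M).
\]
If $p+q+w\leq D$, then $q<D$. So the coefficients have weight $\leq q+w$, and $E^2_{p,q}=0$. This proves \eqref{eq:induction}.

Now take $M=\bQ$ in the same spectral sequence. By \eqref{eq:induction}, we have $E^2_{p,q}=0$ for $q\geq1$ and $p+q\leq D$. This includes the weakly tame case. There $p=0$, the functor $H_0(Y_h,Y_g;-)$ is right exact, and it vanishes on basic pairs because their size is at most $g+1\leq2g-2$. Consequently
\[
H_k(Y'_h,Y'_g)\to H_k(Y_h,Y_g)
\]
is bijective for $k\leq D$ and onto for $k=D+1$. Only finitely many steps affect these degrees, so the same holds for $H_k(X_h,X_g)\to H_k(BG_h,BG_g)$. Pass to the colimit over $h$ and dualize.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $r=r(g)$. We have $r+2=D$ if $g$ is odd and not exceptional, and $r+2=D+1$ otherwise. By Theorems \ref{thmB} and \ref{thmC}, $H^k(B\cD_\infty,B\cD_g)=0$ for $k\leq r+1$. This proves (1) and the injectivity in (2).

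The cokernel in (2) is the kernel of the lower map in the commutative square
\[
\begin{array}{ccc}
H^{r+2}(G_\infty,G_g)&\longrightarrow&H^{r+2}(G_\infty)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H^{r+2}(B\cD_\infty,B\cD_g)&\longrightarrow&H^{r+2}(B\cD_\infty).
\end{array}
\]
The right vertical map is zero, because the Borel classes vanish on each $B\cD_h$. This is deduced in \cite[\S2.4]{ER} from the Dwyer--Weiss--Williams theorem \cite{DWW}. The left vertical map is injective by Theorem \ref{thmC}, and its source is nonzero by Theorem \ref{thmB}. So the cokernel is nonzero. If $g$ is odd and not exceptional, the left vertical map is bijective, and the cokernel has dimension $s_{g-1}$. This proves (2).

By \cite{ER}, applied for large genus, $(\ast)$ holds for $B\cD_\infty$ in degrees $*\leq n-3$. Since $\beta^n_g$ factors through $B\cD_\infty$, part (3) follows from (1) and (2).
\end{proof}

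\begin{thebibliography}{99}
\bibitem{BM} A. Berglund and I. Madsen, \emph{Rational homotopy theory of automorphisms of manifolds}, Acta Math. 224 (2020).
\bibitem{BS} A. Berglund and R. Stoll, \emph{Equivariant algebraic models for relative self-equivalences and block diffeomorphisms}, arXiv:2501.01865.
\bibitem{BL} J.-M. Bismut and J. Lott, \emph{Torus bundles and the group cohomology of $GL(N,\bZ)$}, J. Differential Geom. 47 (1997).
\bibitem{Borel} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem{CL} G. Chenevier and J. Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.
\bibitem{Clozel} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem{DWW} W. Dwyer, M. Weiss and B. Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. 190 (2003).
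\bibitem{ER} J. Ebert and J. Reinhold, \emph{Some rational homology computations for diffeomorphisms of odd-dimensional manifolds}, arXiv:2203.03414.
\bibitem{Franke} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{Franke2} J. Franke, \emph{A topological model for some summand of the Eisenstein cohomology of congruence subgroups}, in: Eisenstein series and applications, Progr. Math. 258, 2008.
\bibitem{GK} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).
\bibitem{GW} T. Goodwillie and M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. 3 (1999).
\bibitem{GG} N. Grbac and H. Grobner, \emph{On the cohomology of $SL_n(\bZ)$ beyond the ``stable range''}, preprint.
\bibitem{Grey} M. Grey, \emph{Rational homological stability for automorphisms of manifolds}, arXiv:1707.07319.
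\bibitem{Koike} K. Koike, \emph{On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters}, Adv. Math. 74 (1989).
\bibitem{Kra} M. Krannich, \emph{A note on rational homological stability for automorphisms of manifolds}, arXiv:1903.09597.
\bibitem{Kup} A. Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. 23 (2019).
\bibitem{KMP} A. Kupers, J. Miller and P. Patzt, \emph{Improved homological stability for certain general linear groups}, Proc. Lond. Math. Soc. 125 (2022).
\bibitem{KRW} A. Kupers and O. Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma 8 (2020).
\bibitem{LiSch} J.-S. Li and J. Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).
\bibitem{LiSun} J.-S. Li and B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. 62 (2019).
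\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem{Perl} N. Perlmutter, \emph{Homological stability for the moduli spaces of products of spheres}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{Ringel} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).
\bibitem{SS} S. Sam and A. Snowden, \emph{Stability patterns in representation theory}, Forum Math. Sigma 3 (2015).
\bibitem{Speh} B. Speh, \emph{Unitary representations of $GL(n,\bR)$ with non-trivial $(\mathfrak g,K)$-cohomology}, Invent. Math. 71 (1983).
\bibitem{Stoll} R. Stoll, \emph{The stable cohomology of self-equivalences of connected sums of products of spheres}, Forum Math. Sigma 12 (2024).
\bibitem{Sul} D. Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $SL_n(\bZ)$ est nulle}, C. R. Acad. Sci. Paris 281 (1975).
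\bibitem{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).
\bibitem{Weiss} M. Weiss, \emph{Embeddings from the point of view of immersion theory I}, Geom. Topol. 3 (1999).
\end{thebibliography}

\end{document}
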